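# Higher order resonances and Arnold's problem on the Poincaré series of moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold asked whether, outside a set of infinite codimension, the numbers of moduli of the jets of a singular vector field, or of a Hamiltonian at a critical point, have a rational generating series. Using the renormalization of Poincaré-Dulac normal forms, we shall show that the answer is negative in both cases. For vector fields in dimension at least five, a finite jet can force the series to contain a theta function, and in higher dimension the counting series of any Diophantine equation. For Hamiltonians, rationality fails as soon as there are two degrees of freedom; with three or more it fails already in codimension two.

## 0. Introduction

Most local classification problems in dynamics have infinitely many invariants, and a first step is to count them order by order. Let $X$ be a formal vector field in $\mathbb K^n$ vanishing at the origin, where $\mathbb K=\mathbb R$ or $\mathbb C$. The changes of coordinates fixing the origin act on the space of $k$-jets of such fields. The *number of moduli* $m_X(k)$ is the codimension of the orbit of the $k$-jet of $X$, and the *Poincaré series* of $X$ is
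$$M_X(t)=\sum_k m_X(k)\,t^k .$$
The same definitions apply to germs of diffeomorphisms, and to Hamiltonians with a critical point at the origin under symplectic changes of coordinates. Only Taylor series are involved, so smooth and analytic germs are included.

In one variable the count is elementary:

- if $X$ has non-zero linear part then $m_X(k)=1$;
- if $X$ has order $\mu\ge2$ then $m_X(k)=\mu$ for $k\ge 2\mu-1$;
- if $X=0$ then $m_X(k)=k$.

In several variables, if $X$ is linear and diagonal then $m_X(k)$ is the number of resonant monomials of degree at most $k$, that is, a number of lattice points in a rational polyhedron. In all these cases $M_X$ is a rational function.

Arnold ([Ar1], [Ar2, Problem 1994-24]) asked whether this is a general rule: *is the Poincaré series rational for all germs outside a set of infinite codimension?* Here a set has infinite codimension if the codimension of the Zariski closure of its $k$-jets tends to infinity with $k$. His list of test cases contains some geometric structures, such as Riemannian metrics, and three singular problems: vector fields at a singular point, Hamiltonian vector fields at a singular point, and maps up to changes of coordinates in source and target.

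The known results are positive. Shmelev [Sh] treated Riemannian metrics, and Sarkisyan [Sa] proved rationality on suitable open sets of jets. Kruglikov and Lychagin [KL] proved it at generic jets for all algebraic pseudogroups acting transitively on the base. Kruglikov [K], whose definition of the number of moduli we follow, computed many examples and discussed the problem at singular jets. As far as we know, it has remained open there.

Our tool is the renormalization of normal forms, as presented by Abate and Raissy [AR] following [WZP] (see also [BS, Mu, San] for vector fields). Here is the idea. The homological operator of the first non-vanishing term of a germ removes the terms in its image. Its kernel is still available, and the next term of the germ defines a second operator, going from the kernel to the cokernel of the first one; and so on. The Poincaré series records the dimensions of all these kernels.

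In [AR] it is shown that the operator of the quadratic term of a germ tangent to the identity has resonances of its own. They are given by *linear* equations in the exponents, and so they recur periodically. We shall see that periodicity can be lost in two ways. The next operator can have resonances given by arbitrary *polynomial* equations. Or else every operator in the sequence can have a large kernel, whose elements are used up too slowly for the count to be rational.

We shall write $O_\nu$ for terms of order at least $\nu$, and $A\equiv B$ when the power series $A-B$ is rational. In Section 2 we shall prove the following

**Theorem 0.1:** *Let $n\ge5$. In the coordinates $(u_1,u_2,y_1,y_2,z_1,\dots,z_{n-5},v)$ put*
$$X^0=(u_1^7+u_2^7)\,v\partial_v+u_1^3u_2^5\,(u_1\partial_{u_1}+u_2\partial_{u_2})+u_1^4u_2^4\,y_1\partial_{y_1}+u_1^5u_2^3\,y_2\partial_{y_2}+u_1^8\sum_i z_i\partial_{z_i}.$$
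*Then every vector field $X=X^0+O_{11}$ satisfies*
$$M_X(t)\equiv\frac{t^{10}}{(1-t)^{n-5}}\sum_{q\ge0}t^{q^2+q}.$$
*In particular $M_X$ is not rational. The same holds for every germ tangent to the identity having the same 10-jet as the time-one map of $X^0$.*

The parabola $q_2=q_1^2$ responsible for this series can be replaced by any equation:

**Theorem 0.2:** *Given $P\in\mathbb Z[q_1,\dots,q_r]$, one can construct a polynomial vector field $X^0$ with integer coefficients, an integer $N>\deg X^0$ and a non-zero polynomial $\pi$ such that every $X=X^0+O_N$ satisfies*
$$M_X(t)\equiv\pi(t)\sum_{Q\in\mathbb N^r,\ P(Q)=0}t^{q_1+\cdots+q_r}.$$
*Consequently, no algorithm decides whether a polynomial vector field with integer coefficients has a rational Poincaré series.*

In Section 3 we shall turn to Hamiltonians. We shall say that a property holds for a *very general* series with a given $N$-jet if it holds outside countably many proper algebraic subsets, each defined by finitely many Taylor coefficients. By Baire's theorem, the series having such a property cannot be contained in a set of infinite codimension, nor in a countable union of them.

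**Theorem 0.3:** *Let $n\ge2$, let $(x,y)$ be symplectic coordinates in $\mathbb K^{2n}$, and put $J_j=x_jy_j$. Let*
$$H^0=\omega_1J_1+\cdots+\omega_nJ_n+B(J),$$
*where $B$ is a non-degenerate quadratic form and the lattice $\Gamma=\{Q\in\mathbb Z^n\mid \sum q_j\omega_j=0\}$ has rank at least two. Then there is a sequence $\rho(k)$ with rational generating series such that, writing $m_H(k)=\rho(k)+a_H(k)$ for $H=H^0+O_5$, we have:*

*(i) $a_H(k)/k^{n-1}\to+\infty$, uniformly in $H$;*

*(ii) for every $N\ge4$ and every $N$-jet extending $H^0$, a very general $H$ with that jet satisfies $a_H(k)=O(k^{n-1/2})$, and its Poincaré series is not rational.*

*The same holds at real elliptic points, where $J_j=(x_j^2+y_j^2)/2$.*

For $n=2$ the hypothesis means that $\omega=0$. For $n\ge3$ it is very mild. Take a frequency vector with two independent resonances and none of order at most four, such as $(1,5,25)$. Birkhoff normalization brings the 4-jet to the form $H^0$, and $B$ is in general non-degenerate. Thus irrationality is the rule on strata of *codimension two*.

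The negative answers do not depend on our convention for counting moduli: they persist if one uses the modality instead, assuming $n\ge6$ in Theorem 0.1 (Remark 3.1). We do not treat Arnold's question for maps, for vector fields in dimensions 2, 3 and 4, or for Hamiltonians with one degree of freedom.

## 1. Renormalization and moduli

In this section we shall express the numbers of moduli by means of homological operators, and collect three elementary lemmas.

**Definition 1.1:** We shall denote by $\mathfrak g$ the Lie algebra of formal vector fields vanishing at the origin, and by $\mathfrak g^{(k)}$ the Lie algebra of their $k$-jets. The *order* $\operatorname{ord}Y$ is the lowest degree of a non-zero homogeneous term of $Y$, so that
$$\operatorname{ord}[X,Y]\ge\operatorname{ord}X+\operatorname{ord}Y-1 .$$
Given $X\in\mathfrak g$, we shall denote by $K_k(X)$ the kernel of the operator $Y\mapsto[X,Y]$ acting on $\mathfrak g^{(k)}$. For Hamiltonians we use instead the series of order at least two, with the Poisson bracket.

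The tangent space to the orbit of the $k$-jet of $X$ is the image of this operator. An endomorphism of a finite dimensional space has kernel and cokernel of the same dimension, and therefore
$$m_X(k)=\dim K_k(X).\tag{1.1}$$
The same formula holds for Hamiltonians. Indexing by the jets of the Hamiltonian vector field would only shift $k$ by one.

**Remark 1.1:** By (1.1), $m_X(k)$ is upper semicontinuous in the Zariski topology, and does not change under complexification. Moreover, real jets are Zariski dense in complex jets, and a real elliptic point becomes of the form $J_j=x_jy_j$ after a complex linear change that multiplies the bracket by a constant. So from now on we shall work over $\mathbb C$.

The first lemma says that if renormalization ends after boundedly many steps, then a finite jet determines the Poincaré series up to a rational function.

**Lemma 1.1:** *Let $X^0\in\mathfrak g$, and assume there are $e_0$, $c\in\mathbb N$ such that*
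$$\operatorname{ord}[X^0,Y]\le\operatorname{ord}Y+c$$
*for all $Y\neq0$ with $\operatorname{ord}Y\ge e_0$. Let $\kappa(k)$ be the dimension of the space of elements of $K_k(X^0)$ of order at least $e_0$. Then for every $X=X^0+O_{c+2}$ the difference $m_X(k)-\kappa(k)$ is eventually constant, and it is bounded independently of $X$ and $k$.*

*Proof:* If $\operatorname{ord}Y\ge e_0$ then $\operatorname{ord}[X-X^0,Y]\ge\operatorname{ord}Y+c+1$, and so $[X,Y]$ and $[X^0,Y]$ have the same order. Hence $K_k(X)$ and $K_k(X^0)$ have the same elements of order at least $e_0$. For $k\ge e_0$ it follows that $m_X(k)-\kappa(k)$ is the dimension of the image of $K_k(X)$ in $\mathfrak g^{(e_0-1)}$. Truncation sends $K_{k+1}(X)$ into $K_k(X)$, so these images form a decreasing sequence of subspaces of a fixed finite dimensional space. □

The second lemma bounds a kernel by a single step of renormalization.

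**Lemma 1.2:** *Let $L$ and $L'$ be endomorphisms of a finite dimensional space. Then for all small $\varepsilon\ne0$ we have*
$$\dim\operatorname{Ker}(L+\varepsilon L')\le\dim\{f\in\operatorname{Ker}L\mid L'f\in\operatorname{Im}L\}.$$

*Proof:* Otherwise there is a sequence $\varepsilon_i\to0$ along which the kernels have a fixed larger dimension, and converge in the Grassmannian to a subspace $V$. Every $f\in V$ is a limit of vectors $f_i$ with $Lf_i=-\varepsilon_iL'f_i$. Then $Lf=0$. Furthermore $L'f_i\in\operatorname{Im}L$ for all $i$, and so $L'f\in\operatorname{Im}L$. This contradicts the assumption on the dimension of $V$. □

**Lemma 1.3:** *A power series $A(t)=\sum a(k)t^k$ is not rational in either of the following cases:*

*(i) it is not a polynomial, and its coefficients have arbitrarily long runs of zeros;*

*(ii) it converges for $|t|<1$, and there is $s\in\mathbb N$ such that $(1-t)^sA(t)\to\infty$ and $(1-t)^{s+1}A(t)\to0$ as $t\to1^-$.*

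*Proof:* The coefficients of a rational series eventually satisfy a linear recurrence, so a long and late enough run of zeros continues forever. In case (ii), the order of the pole at $t=1$ would lie strictly between $s$ and $s+1$. □

## 2. Vector fields and germs tangent to the identity

In this section we shall study vector fields for which renormalization ends after finitely many steps, and can be computed explicitly.

We use coordinates $(x,v)\in\mathbb C^p\times\mathbb C$. Let $\mathcal P=\bigoplus\mathcal P^e$ be the ring of polynomials in $x$, graded by degree, and let $\mathcal V^e$ be the space of homogeneous vector fields of degree $e$ on $\mathbb C^p$.

**Definition 2.1:** We shall say that a homogeneous vector field $W$ on $\mathbb C^p$ is *rigid* if, for all large $e$, the maps $b\mapsto Wb$ on $\mathcal P^e$ and $\xi\mapsto[W,\xi]$ on $\mathcal V^e$ are injective.

**Proposition 2.1:** *Let $a$, $\gamma\ge1$. Take $g\in\mathcal P^a\setminus\{0\}$ and a rigid $W\in\mathcal V^{a+\gamma+1}$, and put*
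$$X^0=g\,v\partial_v+W .$$
*Let $I_g$ be the ideal generated by the partial derivatives of $g$, and let $C(t)=\sum c(e)t^e$ be the Hilbert series of the graded vector space $\mathcal P/(I_g+W\mathcal P)$. Then every $X=X^0+O_{a+2\gamma+2}$ satisfies*
$$M_X(t)\equiv(t+t^2+\cdots+t^\gamma)\,C(t).$$

*Proof:* Every $Y\in\mathfrak g$ is uniquely a sum of terms $v^j(\xi+b\,v\partial_v)$ with $j\ge-1$. Here $\xi$ is a vector field and $b$ a function, both in the variables $x$ only, and $\xi=0$ when $j=-1$. We have
$$\bigl[X^0,v^j(\xi+b\,v\partial_v)\bigr]=v^j\Bigl(jg\,\xi+[W,\xi]+(jg\,b+Wb-\xi g)\,v\partial_v\Bigr),\tag{2.1}$$
where $\xi g$ is the derivative of $g$ along $\xi$. So we can study each $j$ separately.

• *Case $j\ne0$.* The operator of the leading term $g\,v\partial_v$ sends $(\xi,b)$ to $(jg\,\xi,\ jg\,b-\xi g)$, and so it is injective. Hence $\operatorname{ord}[X^0,Y]=\operatorname{ord}Y+a$.

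• *Case $j=0$.* Write $Y=\sum_e Y^{(e)}$, where
$$Y^{(e)}=\xi_e+b_{e-\gamma-1}\,v\partial_v,\qquad \xi_e\in\mathcal V^e,\quad b_{e-\gamma-1}\in\mathcal P^{e-\gamma-1}.$$
The two summands have degrees $e$ and $e-\gamma$. By (2.1),
$$[X^0,Y^{(e)}]=[W,\xi_e]+(Wb_{e-\gamma-1}-\xi_eg)\,v\partial_v ,\tag{2.2}$$
and here the two summands have degrees $e+a+\gamma$ and $e+a$. Different values of $e$ contribute to different monomials, so there are no cancellations among them.

By rigidity there is $e_0$ such that (2.2) does not vanish when $Y^{(e)}\ne0$ has order at least $e_0$. Indeed, if $\xi_e\neq0$ the first summand is non-zero, and otherwise the second one is. In this case
$$\operatorname{ord}[X^0,Y^{(e)}]\le e+a+\gamma\le\operatorname{ord}Y^{(e)}+a+2\gamma .$$

Thus Lemma 1.1 applies with $c=a+2\gamma$, and it remains to compute $\kappa(k)$ for large $k$. All jets of order greater than $k-a$ belong to $K_k(X^0)$, and the dimension of the space they form is a polynomial in $k$. Modulo these jets only the case $j=0$ contributes, and (2.2) gives the following conditions:

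- if $e\le k-a-\gamma$, both summands of (2.2) must vanish, and so $Y^{(e)}=0$;
- if $k-a-\gamma<e\le k-a$, the only condition is $Wb_{e-\gamma-1}=\xi_eg$;
- if $k-a<e\le k-a+\gamma$, the term $b_{e-\gamma-1}$ is free, and $\xi_e$ has already been counted.

The last range contributes a polynomial in $k$. In the middle range, the map $(\xi,b)\mapsto Wb-\xi g$ takes values in $\mathcal P^{e+a-1}$, and its cokernel has dimension $c(e+a-1)$. So its kernel has dimension
$$\dim\mathcal V^e+\dim\mathcal P^{e-\gamma-1}-\dim\mathcal P^{e+a-1}+c(e+a-1).$$
Summing over $e$ we see that, for large $k$, the number $\kappa(k)$ differs from $c(k-1)+\cdots+c(k-\gamma)$ by a polynomial in $k$. □

We next need a supply of rigid fields.

**Lemma 2.2:** *Divide the coordinates of $\mathbb C^p$ into groups numbered $0,\dots,r$, call $u$ the coordinates in the group $0$, and let $E_\alpha$ be the Euler field of the group $\alpha$. If $\varphi_0(u),\dots,\varphi_r(u)$ are linearly independent forms of the same degree $\delta\geq1$, then $W=\sum\varphi_\alpha E_\alpha$ is rigid.*

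*Proof:* Grade functions and vector fields by their weights $w\in\mathbb Z^{r+1}$ with respect to $E_0,\dots,E_r$. The field $W$ has weight $w^*=(\delta,0,\dots,0)$, so it suffices to consider elements of a single weight $w$. Put $\ell=\sum w_\alpha\varphi_\alpha$; it vanishes only when $w=0$.

For a function $b$ we have $Wb=\ell\,b$, which gives the first injectivity. For a vector field $\xi$ we have
$$[W,\xi]=\ell\,\xi-\sum_\alpha(\xi\varphi_\alpha)E_\alpha .$$
Assume that this vanishes and that $w\ne0$, $w^*$. Applying it to $\varphi_0$ we get $(\ell-\delta\varphi_0)\,\xi\varphi_0=0$, and so $\xi\varphi_0=0$. Applying it to $u_i$ we then get $\xi u_i=0$ for all $i$. Hence $\xi\varphi_\alpha=0$ for all $\alpha$, so that $\ell\,\xi=0$ and $\xi=0$. The two excluded weights occur only in degrees $1$ and $\delta+1$. □

We shall now choose $g$ so that the last operator becomes a prescribed matrix, depending affinely on the exponents. Let $s\ge2$, and put
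$$g=u_1^7+\cdots+u_s^7,\qquad \mathcal A=\mathbb C[u]/(u_1^6,\dots,u_s^6),\qquad\sigma=u_1^5\cdots u_s^5 .$$
The top degree of $\mathcal A$ is $5s$, and $\mathcal A^{5s}$ is spanned by $\sigma$. To a symmetric $s\times s$ matrix $S$ we associate the form of degree $5s-2$
$$\lambda_S=\sum_{i\le j}S_{ij}\,\frac{\sigma}{u_iu_j}.$$
In $\mathcal A$ we have
$$u_i\lambda_S=\sum_jS_{ij}\,\frac{\sigma}{u_j},\qquad u_iu_j\lambda_S=S_{ij}\,\sigma .\tag{2.3}$$

The main technical result of this section is the following

**Theorem 2.3:** *Let $S_0,\dots,S_r$ be linearly independent symmetric $s\times s$ matrices, with $s\geq2$, and put $S(Q)=S_0+\sum q_\alpha S_\alpha$. Let $h\ge0$. In the coordinates $(u,y,z,v)\in\mathbb C^s\times\mathbb C^r\times\mathbb C^h\times\mathbb C$ put*
$$X^0=g\,v\partial_v+\lambda_{S_0}\sum_iu_i\partial_{u_i}+\sum_{\alpha=1}^r\lambda_{S_\alpha}\,y_\alpha\partial_{y_\alpha}+u_1^{5s-2}\sum_iz_i\partial_{z_i}.$$
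*Then every $X=X^0+O_{10s-9}$ satisfies*
$$M_X(t)\equiv\frac{t^{5s}(1+t+\cdots+t^{5s-10})}{(1-t)^h}\sum_{Q\in\mathbb N^r}\operatorname{corank}S(Q)\;t^{q_1+\cdots+q_r}.$$

*Proof:* The field $W=X^0-g\,v\partial_v$ is rigid by Lemma 2.2. So we can apply Proposition 2.1 with $a=7$ and $\gamma=5s-9$, and we must compute $C(t)$.

We have $\mathcal P/I_g=\mathcal A\otimes\mathbb C[y,z]$, and $u_1^{5s-2}$ vanishes in $\mathcal A$. Hence if $f(u)$ is a form of degree $j$ then, modulo $I_g$,
$$W\bigl(f\,y^Qz^R\bigr)=f\,\lambda_T\,y^Qz^R,\qquad\text{where}\quad T=jS_0+\sum q_\alpha S_\alpha .$$
For fixed $Q$ and $R$, formula (2.3) gives the rank of $f\mapsto f\lambda_T\in\mathcal A^{j+5s-2}$:

- if $j=0$ it is $1$, except for $Q=0$, when it is $0$;
- if $j=1$ it is $s-\operatorname{corank}S(Q)$;
- if $j=2$ it is $1$, because $T\ne0$;
- if $j\ge3$ it is $0$.

Writing $Z(t)=\sum_Q\operatorname{corank}S(Q)\,t^{q_1+\cdots+q_r}$, we obtain
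$$(1-t)^h\,C(t)=\frac{(1+t+\cdots+t^5)^s-t^{5s-2}-s\,t^{5s-1}-t^{5s}}{(1-t)^r}+t^{5s-2}+t^{5s-1}Z(t),$$
and the assertion follows. □

*Proof of Theorem 0.1:* Apply Theorem 2.3 with $s=r=2$, $h=n-5$ and
$$S(Q)=\begin{pmatrix}1&q_1\\ q_1&q_2\end{pmatrix}.$$
The corank is $1$ if $q_2=q_1^2$, and $0$ otherwise. This gives the formula, and $M_X$ is not rational by Lemma 1.3.(i).

For every $k$, the time-one map is a bijection between the $k$-jets of vector fields of order at least two and the $k$-jets of germs tangent to the identity. It commutes with changes of coordinates, so corresponding jets have the same stabilizer. The spaces of $k$-jets of vector fields and of diffeomorphisms have the same dimension, and therefore corresponding jets have the same number of moduli. □

**Remark 2.1:** The new resonant terms can be written down. For $n=5$ they are
$$(u_1^5u_2^4-q\,u_1^4u_2^5)\,y_1^{q}\,y_2^{q^2}\,v\partial_v,\qquad q\in\mathbb N .$$
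They are orthogonal to the image of $[X^0,\cdot\,]$ with respect to the Fischer Hermitian product, which is the one used in [AR] to choose normal forms.

To prove Theorem 0.2 we shall write a polynomial as a determinant, in the spirit of Valiant [V]. The idea of encoding Diophantine equations in the exponents of a power series is due to Denef and Lipshitz [DL].

*Proof of Theorem 0.2:* Write $P=\sum_{|\beta|\le D}c_\beta q^\beta$. For every $\beta\ne0$ choose an index $i$ with $\beta_i>0$, and let $\beta'$ be obtained from $\beta$ by lowering $\beta_i$ by one. Consider the square linear system, in the unknowns $w_\beta$ with $|\beta|\le D$,
$$w_\beta-q_i\,w_{\beta'}=0\quad(\beta\neq0),\qquad\qquad\sum c_\beta w_\beta=0 .$$
The first equations say that $w_\beta=q^\beta w_0$. So the matrix $A(Q)$ of the system, which is affine in $Q$, has corank $1$ when $P(Q)=0$, and is invertible otherwise. Put
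$$S(Q)=\begin{pmatrix}0&A(Q)\\ A(Q)^T&0\end{pmatrix}\oplus\operatorname{diag}(1,1+q_1,\dots,1+q_r).$$
The last block is invertible for $Q\in\mathbb N^r$, and it makes $S_0,\dots,S_r$ linearly independent. The corank of $S(Q)$ is $2$ at the zeros of $P$ and $0$ elsewhere. Theorem 2.3 with $h=0$ then gives the formula.

Now take any $P_0\in\mathbb Z[q_1,\dots,q_{r-2}]$, and apply the construction to
$$P=P_0^2+(q_1+\cdots+q_r-q_r^2)^2 .$$
If $P_0$ has no zeros in $\mathbb N^{r-2}$ then $M_{X^0}$ is rational. If it has one, then the values of $q_1+\cdots+q_r$ at the zeros of $P$ are all squares, and they include all large squares. So $M_{X^0}$ is not rational, by Lemma 1.3.(i). By Matiyasevich's theorem [M], no algorithm decides whether an integer polynomial has a zero in natural numbers, and we are done. □

## 3. Resonant Hamiltonians

In this section we shall prove Theorem 0.3. Here renormalization never ends. Polynomials in the actions $J$ can be corrected to first integrals to any order, provided that one can divide by more and more small denominators. We shall estimate from both sides how many of them survive up to order $k$.

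We use the bracket $\{f,g\}=\sum_j(\partial_{y_j}f\,\partial_{x_j}g-\partial_{x_j}f\,\partial_{y_j}g)$. Degrees refer to the variables $(x,y)$, so that each $J_j$ has degree two. For $Q\in\mathbb Z^n$ we put
$$|Q|=\sum|q_j|,\qquad\mu_Q=\prod_{q_j>0}x_j^{q_j}\prod_{q_j<0}y_j^{-q_j},\qquad\partial_Q=\sum q_j\frac{\partial}{\partial J_j},\qquad\ell_Q=\partial_QB .$$
Then
$$\{\varphi(J),\psi(J)\mu_Q\}=(\partial_Q\varphi)\,\psi\,\mu_Q .\tag{3.1}$$
Since $B$ is non-degenerate, $Q\mapsto\ell_Q$ is injective. In particular, non-proportional vectors give non-proportional linear forms in $J$.

**Definition 3.1:** Put $H_2=\sum\omega_jJ_j$. The *resonant algebra* is the Poisson algebra of polynomials commuting with $H_2$, that is
$$\mathcal R=\bigoplus_{Q\in\Gamma}\mathbb C[J]\,\mu_Q .$$
We shall denote by $\mathcal R^e$ its part of degree $e$, and we shall say that a series is *resonant* if all its homogeneous terms belong to $\mathcal R$. Finally we set
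$$\rho(k)=\dim\mathcal R^{k-1}+\dim\mathcal R^k .$$

By Gordan's lemma $\mathcal R$ is finitely generated, and so $\sum\rho(k)t^k$ is rational.

By Birkhoff normalization, every $H=H^0+O_5$ is symplectically conjugated to a series $H_2+G$, where $G=B+O_5$ is resonant. The operator $\{H_2+G,\cdot\}$ preserves the eigenspaces of $\{H_2,\cdot\}$. On jets it is invertible on those with non-zero eigenvalue, where it is a non-zero scalar plus a nilpotent operator. Hence (1.1) becomes
$$m_H(k)=\dim\operatorname{Ker}\bigl(\{G,\cdot\}\colon\mathcal R^{(k)}\to\mathcal R^{(k)}\bigr),\tag{3.2}$$
where $\mathcal R^{(k)}=\mathcal R^2\oplus\cdots\oplus\mathcal R^k$, and terms of degree greater than $k$ are discarded. This kernel contains $\mathcal R^{k-1}\oplus\mathcal R^k$. So for $k\geq4$ the number $a_H(k)=m_H(k)-\rho(k)$ is the dimension of the quotient.

We start with the lower bound.

**Lemma 3.1:** *For every $i\ge1$ there is a non-zero form $D_i(J)$, depending only on $H^0$ and $i$, with the following property. If $G=B+O_5$ is resonant and $\varphi(J)$ is a homogeneous multiple of $D_i$ of degree $e$, then there is $f\in\mathcal R$ such that*
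$$f=\varphi+O_{e+1}\qquad\text{and}\qquad\{G,f\}=O_{e+i+3}.$$

*Proof:* Let $\mathcal R'$ be the graded Poisson algebra obtained from $\mathcal R$ by inverting all the $\ell_Q$ with $Q\in\Gamma\setminus\{0\}$. We work with formal sums of homogeneous elements of $\mathcal R'$ whose degrees are bounded below.

By (3.1), every element of $\mathcal R'$ of degree $d\ge5$ is the sum of a rational function of $J$ and of a bracket $\{B,\chi\}$, with $\chi\in\mathcal R'$ of degree $d-2$. The operator $\{\chi,\cdot\}$ raises degrees by $d-4\ge1$. So $\exp\{\chi,\cdot\}$ is a Poisson automorphism, and it changes a series $B+O_5$ by $-\{B,\chi\}+O_{d+1}$. Doing this for $d=5,\dots,i+4$ we get a Poisson automorphism $\Psi$, which preserves leading terms, such that
$$\Psi G=G^*(J)+O_{i+5}$$
for a suitable rational function $G^*$. Functions of $J$ commute with each other, and therefore
$$\{G,\Psi^{-1}\varphi\}=\Psi^{-1}\{\Psi G,\varphi\}=O_{e+i+3}.$$
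Let $f$ be the sum of the terms of $\Psi^{-1}\varphi$ of degree at most $e+i$. Then $f=\varphi+O_{e+1}$ and $\{G,f\}=O_{e+i+3}$. It remains to get rid of the denominators.

Put $\eta_j=\Psi^{-1}J_j-J_j$, which has order at least $3$. Taylor's formula gives
$$\Psi^{-1}\varphi=\varphi(J+\eta)=\sum_\beta\frac{\partial^\beta\varphi(J)}{\beta!}\,\eta^\beta ,$$
and the summand of index $\beta$ has order at least $e+|\beta|$. So $f$ involves only the indices with $|\beta|\le i$, and only the terms of $\eta$ of degree at most $i+2$.

These terms are polynomials in finitely many Taylor coefficients of $G$, with coefficients in $\mathcal R'$. Thus they have a common homogeneous denominator $\Delta(J)$, independent of $G$. Take $D_i=\Delta^{2i}$. If $D_i$ divides $\varphi$ and $|\beta|\le i$, then $\Delta^{|\beta|}$ divides $\partial^\beta\varphi$. Hence $f\in\mathcal R$. □

*Proof of Theorem 0.3.(i):* Fix $i$. When $k-i-2\le e\le k-2$, the polynomials $f$ of Lemma 3.1 belong to the kernel in (3.2). Those with linearly independent leading terms are independent modulo $\mathcal R^{k-1}\oplus\mathcal R^k$.

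There are at least $i/2$ even values of $e$ in this range. For each of them, the multiples of $D_i$ of degree $e$ in $\mathbb C[J]$ form a space of dimension asymptotic to $(k/2)^{n-1}/(n-1)!$. Hence
$$\liminf_{k\to+\infty}\ \inf_H\ \frac{a_H(k)}{k^{n-1}}\ge\frac{i}{2^n(n-1)!},$$
and $i$ is arbitrary. □

For the upper bound we shall compute a single step of renormalization. The condition that appears is the one used by Poincaré to prove non-integrability ([P, Chapter V]; see also [Ko]). What we need is a count of the degrees in which it is effective.

**Lemma 3.2:** *Given $N\ge4$, there are a resonant series $K=O_{N+1}$ and a constant $C>0$ with the following property. For every large $k$ there is $\varepsilon\ne0$ such that the kernel of $\{B+\varepsilon K,\cdot\}$ on $\mathcal R^{(k)}$ has dimension at most $\rho(k)+Ck^{n-1/2}$.*

*Proof:* Choose linearly independent $Q_1$, $Q_2\in\Gamma$. Put $\Gamma'=\mathbb ZQ_1+\mathbb ZQ_2$ and
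$$K=\sum_{Q\in\Gamma',\ |Q|>N}\mu_Q .$$
We apply Lemma 1.2 to the operators $L=\{B,\cdot\}$ and $L'=\{K,\cdot\}$ on $\mathcal R^{(k)}$.

By (3.1), $L$ acts on $\mathbb C[J]\mu_Q$ as multiplication by $\ell_Q$. So $\operatorname{Ker}L$ is the direct sum of $\mathcal R^{k-1}\oplus\mathcal R^k$, which is annihilated by $L'$, and of the polynomials in $J$ of degree between $2$ and $k-2$. For such a polynomial $f$ we have
$$L'f=-\sum_{Q\in\Gamma',\ |Q|>N}(\partial_Qf)\,\mu_Q .$$
Assume that $L'f\in\operatorname{Im}L$, and let $\varphi$ be the part of $f$ of degree $2j$. Then
$$\ell_Q\ \text{divides}\ \partial_Q\varphi\qquad\text{for all }Q\in\Gamma'\text{ with }N<|Q|\le k-2j .\tag{3.3}$$

Consider the linear vector field $\mathcal D=\ell_{Q_2}\partial_{Q_1}-\ell_{Q_1}\partial_{Q_2}$ in the variables $J$. If $Q=\alpha Q_1+\beta Q_2$ we have
$$\alpha\,\mathcal D\varphi=\ell_{Q_2}\partial_Q\varphi-\ell_Q\partial_{Q_2}\varphi,\qquad\beta\,\mathcal D\varphi=\ell_Q\partial_{Q_1}\varphi-\ell_{Q_1}\partial_Q\varphi .$$
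So all the forms $\ell_Q$ in (3.3) divide $\mathcal D\varphi$, which is a form of degree $j<k$ in $J$.

Primitive vectors have positive density in $\Gamma'$. Hence there is $C_1$ such that, if $k$ is large and $k-2j\ge C_1\sqrt k$, then more than $k$ pairwise non-proportional forms occur in (3.3). For these values of $j$ we must have $\mathcal D\varphi=0$.

The field $\mathcal D$ is non-zero and annihilates $B$, so it is not a multiple of the Euler field. Therefore there is a point $J^0$ such that $\mathcal D(J^0)$ and $J^0$ are linearly independent. Choose a linear hyperplane containing $J^0$ but not $\mathcal D(J^0)$. A polynomial first integral of $\mathcal D$ is determined by its restriction to this hyperplane. So the forms of degree $j$ in $J$ with $\mathcal D\varphi=0$ span a space of dimension $O(k^{n-2})$.

Thus the values of $j$ with $k-2j\ge C_1\sqrt k$ contribute $O(k^{n-1})$ altogether. The remaining values are $O(\sqrt k)$ in number, and each of them contributes $O(k^{n-1})$. Lemma 1.2 then yields the assertion. □

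*Proof of Theorem 0.3.(ii):* Take a Hamiltonian with the given $N$-jet. A symplectic change of coordinates $\Phi$ brings it to the form
$$H_2+B+G_5+\cdots+G_N+O_{N+1},$$
with $G_e\in\mathcal R^e$. Fix a large $k$, and take $K$ and $\varepsilon$ as in Lemma 3.2. By semicontinuity, for small $\tau\neq0$ the bound of that lemma also holds for
$$G_\tau=B+\sum_{e=5}^N\tau^{e-4}G_e+\varepsilon K .$$
Rescaling does not change the dimension of the kernel, and
$$\tau^4\,G_\tau(x/\tau,y/\tau)=B+G_5+\cdots+G_N+K'$$
for some resonant $K'=O_{N+1}$. We add $H_2$ to this series and go back by means of $\Phi^{-1}$. By (3.2), we obtain a Hamiltonian $H$ with the given $N$-jet and with $a_H(k)\le Ck^{n-1/2}$.

By Remark 1.1, the same inequality then holds on a non-empty Zariski open set of $k$-jets extending the given $N$-jet. The constant $C$ does not depend on $k$, so a very general $H$ satisfies it for all large $k$.

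For such an $H$ put $A(t)=\sum a_H(k)t^k$. As $t\to1^-$, part (i) gives $(1-t)^nA(t)\to+\infty$, whereas the upper bound gives $A(t)=O\bigl((1-t)^{-n-1/2}\bigr)$. By Lemma 1.3.(ii), the series $A\equiv M_H$ is not rational. □

**Remark 3.1:** One may prefer to count moduli by the *modality* $\widetilde m(k)$, that is, the least $m$ such that a neighbourhood of the $k$-jet is covered by finitely many $m$-parameter families of orbits. Let $\mathcal C$ be the set of all series sharing a fixed finite jet with $X$, and let $c$ be its codimension. Semicontinuity and a count of dimensions give, for large $k$,
$$\min_{X'\in\mathcal C}m_{X'}(k)-c\ \le\ \widetilde m_X(k)\ \le\ m_X(k),$$
and the same holds for Hamiltonians.

In Theorem 0.3 the lower bound is uniform in $H$. So $\widetilde m_H(k)-\rho(k)$ satisfies the estimates in (i) and (ii), and the conclusion is unchanged.

In Theorem 0.1, Lemma 1.1 gives $\widetilde m_X(k)=m_X(k)+O(1)$. Now $\sum t^{q^2+q}$ is comparable to $(1-t)^{-1/2}$ as $t\to1^-$, while a bounded sequence contributes $O\bigl((1-t)^{-1}\bigr)$. So for $n\ge6$ the generating series of the modalities is, up to a rational function, comparable to $(1-t)^{-(n-5)-1/2}$. By Lemma 1.3.(ii) it is not rational.

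## References

[AR] M. Abate, J. Raissy: *Formal Poincaré-Dulac renormalization for holomorphic germs.* Discrete Contin. Dyn. Syst. **33** (2013), 1773–1807.

[Ar1] V.I. Arnold: *Mathematical problems in classical physics.* In **Trends and perspectives in applied mathematics**, Appl. Math. Sci. **100**, Springer, New York, 1994, pp. 1–20.

[Ar2] V.I. Arnold: **Arnold's problems.** Springer, Berlin, and PHASIS, Moscow, 2004.

[BS] A. Baider, J. Sanders: *Further reduction of the Takens-Bogdanov normal form.* J. Diff. Eq. **99** (1992), 205–244.

[DL] J. Denef, L. Lipshitz: *Power series solutions of algebraic differential equations.* Math. Ann. **267** (1984), 213–238.

[K] B. Kruglikov: *Poincaré function for moduli of differential-geometric structures.* Moscow Math. J. **19** (2019), 761–788.

[KL] B. Kruglikov, V. Lychagin: *Global Lie-Tresse theorem.* Selecta Math. **22** (2016), 1357–1411.

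[Ko] V.V. Kozlov: **Symmetries, topology and resonances in Hamiltonian mechanics.** Springer, Berlin, 1996.

[M] Yu.V. Matiyasevich: **Hilbert's tenth problem.** MIT Press, Cambridge, MA, 1993.

[Mu] J. Murdock: *Hypernormal form theory: foundations and algorithms.* J. Diff. Eq. **205** (2004), 424–465.

[P] H. Poincaré: **Les méthodes nouvelles de la mécanique céleste, I.** Gauthier-Villars, Paris, 1892.

[Sa] R.A. Sarkisyan: *Rationality of the Poincaré series in Arnold's local problems of analysis.* Izv. Math. **74** (2010), 411–438.

[San] J. Sanders: *Normal form theory and spectral sequences.* J. Diff. Eq. **192** (2003), 536–552.

[Sh] A.S. Shmelev: *Functional moduli of germs of Riemannian metrics.* Funct. Anal. Appl. **31** (1997), 119–125.

[V] L.G. Valiant: *Completeness classes in algebra.* In **Proceedings of the 11th ACM Symposium on Theory of Computing**, 1979, pp. 249–261.

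[WZP] D. Wang, M. Zheng, J. Peng: *Further reduction of normal forms and unique normal forms of smooth maps.* Internat. J. Bifur. Chaos **18** (2008), 803–825.
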